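\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\p}{\mathfrak p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Xt}{\widetilde X}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Jacobian ideals in families and Mond's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mond's conjecture, which bounds the $\mathcal A_e$-codimension of a map germ from $\C^n$ to $\C^{n+1}$ by its image Milnor number, for germs of corank one in every dimension and for germs of arbitrary corank when $n\le 4$. We deduce it from a specialization principle for Jacobian ideals, which rests on a bound for the projective dimension of the logarithmic forms along the image of a stable map.
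\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to compare the two basic invariants of a holomorphic map germ $f:(\C^n,S)\to(\C^{n+1},0)$ with an isolated instability. One counts the deformations of $f$, and the other counts the vanishing cycles of its image.

The model is the inequality $\tau\le\mu$ between the Tjurina and Milnor numbers of an isolated hypersurface singularity. For a map germ the role of $\tau$ is played by the $\mathcal A_e$-codimension $\codim(f)$. In 1991, Mond \cite{Mo1} showed that the image of a stable perturbation of $f$ has the homotopy type of a wedge of $n$-spheres. The number of spheres is the \emph{image Milnor number} $\mu_I(f)$. Stable perturbations exist if $f$ has corank one, or if $(n,n+1)$ lies in Mather's range of nice dimensions, which means $n\le14$.

\begin{conjecture}[Mond]\label{conj}
If $f$ is $\mathcal A$-finite and $n\le 14$, then $\codim(f)\le\mu_I(f)$, with equality if $f$ is weighted homogeneous.
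\end{conjecture}

The case $n=2$ was settled in 1991 by de Jong and van Straten \cite{JS} and by Mond \cite{Mo1}, and the case $n=1$ in 1995 by Mond \cite{Mo2}. Damon and Mond \cite{DM} proved the analogous statement for discriminants, when the dimension of the source is at least that of the target. Their proof uses that discriminants of stable maps are free divisors, which images are not.

For $n\ge3$ the conjecture has been known in special cases, such as corank one germs of codimension one \cite{CMW}. Fern\'andez de Bobadilla, Nu\~no-Ballesteros and Pe\~nafort Sanchis \cite{FNP} reduced it to the Cohen--Macaulayness of a Jacobian module, and further to a suitable sequence of examples of unbounded multiplicity. Gim\'enez Conejero and Nu\~no-Ballesteros \cite{GN} showed that a corank one germ with $\mu_I=0$ is stable. Very recently, Rim\'anyi \cite{Ri} proved the conjecture for corank one germs with $n=3$. To our knowledge it was open for $n=3$ in higher corank, and for every $n\ge4$ even in corank one. We prove the following.

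\begin{theorem}\label{main}
Let $f:(\C^n,S)\to(\C^{n+1},0)$ be $\mathcal A$-finite, and let $g$ be a reduced equation of its image. Assume that $f$ has corank at most one or that $n\le4$. Then
\[
\codim(f)\le\mu_I(f).
\]
Equality holds if and only if $g$ belongs to its Jacobian ideal. In particular, it holds if $f$ is weighted homogeneous.
\end{theorem}

Our specialization principle has a parallel in the work of Polini, Trung, Ulrich and Validashti on integral dependence \cite{PTUV}. They compare two ideals $I\subset J$ only at the finitely many primes where $I$ has maximal analytic spread. They show that the parameters of a family are transversal to these primes when the multiplicity sequence does not jump, and they obtain a principle of specialization of integral dependence \cite[3.3, 4.1 and 4.4]{PTUV}.

In place of integral dependence we consider membership in an ideal. For us $J$ is the Jacobian ideal of the image of a stable unfolding, and $I$ is generated by the derivatives along the fibers. We show that membership of an element of $J$ in $I$ is again decided at primes of maximal analytic spread, and that the parameters form a regular sequence on $J/I$ (Theorem~\ref{spec}). Here the implication runs from the primes to the numbers. It follows that a length on the special fiber, which bounds $\codim(f)$, equals a multiplicity on the general fiber, which is $\mu_I(f)$.

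Controlling the primes requires a different tool from that of \cite{PTUV}. We prove that the logarithmic $p$-forms along the image of a stable germ have projective dimension at most $p$, for all $p$ in corank one and for $p\le3$ in general (Theorem~\ref{tame}). This bound substitutes for freeness. We do not know it for $p\ge4$ in higher corank, so Conjecture~\ref{conj} remains open when $5\le n\le14$ and the corank is at least two.

\section{Preliminaries}

This section collects standard material on stable maps and sets up the Jacobian module. Our general reference is \cite{MN}.

Let $f:(\C^n,S)\to(\C^{n+1},0)$ be holomorphic, with $S$ finite. Write $\theta_n$, $\theta_{n+1}$ and $\theta(f)$ for the germs of vector fields on the source, on the target and along $f$. Set $tf(\xi)=df(\xi)$, $\omega f(\eta)=\eta\circ f$ and
\[
T^1_f=\theta(f)\big/\big(tf(\theta_n)+\omega f(\theta_{n+1})\big),\qquad \codim(f)=\dim_\C T^1_f .
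\]
The germ is \emph{stable} if $T^1_f=0$, and \emph{$\mathcal A$-finite} if $T^1_f$ has finite dimension. An $\mathcal A$-finite germ is stable away from the origin of the target, is the normalization of its image, and has a stable unfolding. Every unfolding of a stable germ is trivial. The \emph{corank} is the largest dimension of $\ker df$ at a point of $S$.

Let $F:\Xt\to Y$ be a small representative of a stable germ $(\C^d,S)\to(\C^N,0)$, where $N=d+1$. Let $X$ be its image and $G$ a reduced equation of $X$. Write $R=\OO_{Y,0}$ and $A=(F_*\OO_{\Xt})_0$. Then $\pd_RA=1$ and $\Ext^1_R(A,R)\cong A$. Let $U\subset Y$ be the open set of points all of whose preimages have corank at most one. We use the following facts.

\begin{enumerate}
\item[(F1)] The map $F$ is stable at every point, and distinct branches are transversal. The points of corank $i$ have codimension $i(i+1)$ in $\Xt$. In particular, $Y\setminus U$ has codimension at least $7$.
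\item[(F2)] The points of $U$ whose preimages have local multiplicities $m_1,\dots,m_l$ form a submanifold of codimension $\sum(2m_i-1)$. At such a point the branches of $X$ are defined by weighted homogeneous polynomials, with positive weights, in disjoint sets of coordinates. A branch with $m_i=1$ is a hyperplane, and a branch with $m_i=2$ is a Whitney umbrella $x^2=y^2z$.
\item[(F3)] Over $U$, the closure $D^k\subset\Xt^k$ of the set of $k$-tuples of distinct points with a common image is empty or smooth of dimension $N-k$ \cite{MM}.
\end{enumerate}

By (F1) and (F2), the divisor $X$ has normal crossings on an open set $Y^\circ$ whose complement has codimension at least $3$. The map $D^k\to U$ is finite. Following Goryunov and Mond \cite{GM}, we consider the part $\E_k^j$ of the direct image of $\Omega^j_{D^k}$ on which the symmetric group acts by the sign. It is a direct summand of a Cohen--Macaulay sheaf of codimension $k$, so
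\begin{equation}\label{pdE}
\pd\E_k^j\le k\quad\text{on } U.
\end{equation}

A meromorphic form $\omega$ is \emph{logarithmic} if $G\omega$ and $dG\wedge\omega$ are holomorphic. The sheaves $\Omega^p(\log X)$ of such forms are reflexive and closed under exterior products \cite{Sa}. We write $\Theta$ for the $R$-module of vector fields tangent to $X$.

\begin{lemma}\label{theta}
The map $\omega F$ induces an isomorphism $\theta_N/\Theta\cong\theta(F)/tF(\theta_d)$, and $\pd\Theta\le1$.
\end{lemma}

\begin{proof}
Surjectivity is the definition of stability. The kernel consists of the vector fields that lift to $\Xt$. These are the fields tangent to $X$, because derivations lift to the normalization \cite{Se}. The module $\theta(F)/tF(\theta_d)$ is the cokernel of an injection $A^d\to A^N$, so its projective dimension is at most $2$.
\end{proof}

We also need the extension theorem of Scheja \cite{Sc}, in the following form.

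\begin{lemma}\label{ext}
Let $j$ be the inclusion of the complement of an analytic subset of codimension at least $c$ in $Y$. If $\mathcal F$ is coherent and $\pd\mathcal F\le c-3$ at every point, then $j_*j^*\mathcal F=\mathcal F$ and $R^1j_*j^*\mathcal F=0$.
\end{lemma}

\begin{setting}\label{set}
Let $f$ be as in Theorem~\ref{main}, and let $F(x,u)=(f_u(x),u)$ be a stable unfolding with parameters $u=u_1,\dots,u_r$. Thus $N=n+1+r$ and $R=\C\{y_0,\dots,y_n,u\}$. After adding a trivial parameter $t$ and multiplying $G$ by $e^t$, we may assume that $\chi(G)=G$ for some vector field $\chi$. Write $G_u$ for the restriction of $G$ to a fiber, and choose $G$ so that $G_0=g$. Let $J$ be the Jacobian ideal of $G$, and set
\[
I=(\partial G/\partial y_0,\dots,\partial G/\partial y_n),\qquad M=J/I,\qquad \overline M=M/(u)M .
\]
\end{setting}

In this setting $f_u$ is stable for general $u$. The stable germs of the maps $f_u$ have corank at most one; for $n\le4$ this follows from (F1). By Siersma's theorem \cite{Si,Mo1}, the number $\mu_I(f)$ is the sum of the Milnor numbers of the critical points of $G_u$ outside $X$, for general $u$.

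Let $\Theta_0$ be the module of vector fields that annihilate $G$, so that $\Theta=\Theta_0\oplus R\chi$. For a vector field $\eta$ put $\eta(u)=(\eta(u_1),\dots,\eta(u_r))\in R^r$. The derivatives $\partial G/\partial u_j$ generate $M$ and give an isomorphism
\begin{equation}\label{pres}
M\cong R^r/\Theta_0(u).
\end{equation}
The next lemma is essentially contained in \cite{Da,DM,FNP}. We include the short proof.

\begin{lemma}\label{known}
Adopt Setting~\ref{set}.
\begin{enumerate}
\item[(a)] One has $T^1_f\cong\overline M/R\chi(u)$. The class of $\chi(u)$ in $\overline M$ vanishes if and only if $g$ belongs to its Jacobian ideal.
\item[(b)] The sheaf defined by $M$ vanishes at every point $(y,u)\in X$ at which $f_u$ is stable. The module $M$ is finite over $\C\{u\}$, of rank $\mu_I(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $F$ is an unfolding, $\theta(F)/tF(\theta_d)$ reduces modulo $(u)$ to $\theta(f)/tf(\theta_n)$. The fields $\partial/\partial y_i$ generate the image of $\omega f$. Hence Lemma~\ref{theta} gives $T^1_f\cong R^r/(\Theta(u)+(u)R^r)$, which is $\overline M/R\chi(u)$ by \eqref{pres}.

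The class of $\chi(u)$ vanishes exactly when some vector field $\chi'$ tangent to $\{u=0\}$ satisfies $\chi'(G)=G$. Restricting such a field shows that $g$ lies in its Jacobian ideal. Conversely, suppose that $\eta_0(g)=g$. The field $\eta_0$ lifts to a field $\xi_0$ on the source of $f$. Regard both as independent of $u$. Then $\omega F(\eta_0)-tF(\xi_0)$ vanishes for $u=0$. By stability it equals $\sum u_j(\omega F(\eta_j)+tF(\xi_j))$ for some $\eta_j$ and $\xi_j$. So $\eta=\eta_0-\sum u_j\eta_j$ belongs to $\Theta$ and is tangent to $\{u=0\}$. We have $\eta(G)=hG$ with $h=1$ on $\{u=0\}$, and we take $\chi'=\eta/h$.

(b) Near such a point the unfolding is trivial. By (F2) there are coordinates, compatible with the projection to the parameters, in which $G$ is a unit times a weighted homogeneous polynomial in the fiber variables. The Euler field multiplies $G$ by a unit, so $G\in I$. The derivatives of $G$ with respect to the parameters are multiples of $G$. Therefore $J=I$ at this point.

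Outside $X$ the ideal $J$ is the unit ideal, because $G\in J$. There the fibers of $M$ are the Milnor algebras of the functions $G_u$. Near the origin $g$ has no critical point outside its zero set, so $\overline M$ has finite length and $M$ is finite over $\C\{u\}$. Its general fiber has dimension $\mu_I(f)$ by Siersma's theorem.
\end{proof}

\section{The main technical result}

In this section $F$ is an arbitrary stable germ. We bound the projective dimension of $\Omega^p(\log X)$ by filtering it with forms on the multiple point spaces.

Near a point of $Y^\circ$ the divisor $X$ has an equation $z_1\cdots z_l=0$. Let $W_k\subset\Omega^p(\log X)$ consist of the forms that, near every such point, are sums of terms involving at most $k$ of the factors $dz_i/z_i$. Then $W_0=\Omega^p_Y$ and $W_p=\Omega^p(\log X)$. The first lemma extends Deligne's description of this filtration from $Y^\circ$ to $U$.

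\begin{lemma}\label{res}
On $U$ one has $W_k/W_{k-1}\cong\E_k^{p-k}$ for $1\le k\le p$.
\end{lemma}

\begin{proof}
On $Y^\circ$ the isomorphism is given by the $k$-fold Poincar\'e residue \cite[3.1.5]{De}. Hence a section $\omega$ of $W_k$ has a residue on the part of $D^k$ over $Y^\circ$, and this residue vanishes if and only if $\omega\in W_{k-1}$. We must show that the residue extends holomorphically to $D^k$, and that every alternating form occurs.

Since $D^k$ is smooth, it suffices to extend in codimension one. A stratum as in (F2) can meet the image of $D^k$ only if $\sum m_i\ge k$. Its preimage in $D^k$ then has codimension at least
\[
\textstyle\sum(2m_i-1)-k=\sum(m_i-1)+\big(\sum m_i-k\big).
\]
So the only stratum outside $Y^\circ$ that matters has multiplicities $2,1,\dots,1$ with sum $k$. There $X$ is given by $(x^2-y^2z)\,w_1\cdots w_{k-2}=0$ in coordinates $x,y,z,w$. Each component of $D^k$ is parametrized by $x=y=w_1=\dots=w_{k-2}=0$ and $z=s^2$.

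Expand $\omega$ in products of the $dw_i/w_i$ for $i\le k-2$ and the remaining $dw_i$. The coefficients are logarithmic forms along the umbrella in $\C^3$ that depend holomorphically on $w$. Thus we only need to examine double residues on the umbrella, and these occur in degrees $2$ and $3$. With $a=x-sy$ and $b=x+sy$ one has
\[
\nu:=\frac{dx\wedge dy\wedge dz}{x^2-y^2z}=\frac{da}{a}\wedge\frac{db}{b}\wedge ds .
\]
A logarithmic $3$-form is $h\nu$ with $h$ holomorphic, and its residue $h\,ds$ is holomorphic. A logarithmic $2$-form is the contraction of $\nu$ with a field $\eta$ tangent to the umbrella, and its residue is $\eta(z)/2s$. The flow of $\eta$ fixes the pinch point. Hence $\eta(z)$ is divisible by $z=s^2$ on the line $x=y=0$, and this residue is holomorphic too.

We turn to surjectivity, which is a local question. Apply Lemma~\ref{ext} to the locally free sheaves $\Omega^q_Y$ and the inclusion of $Y^\circ$. It shows that every holomorphic form $\alpha$ on $\Xt$ is locally the residue of a logarithmic form $\omega_\alpha\in W_1$. The product $\omega_{\alpha_1}\wedge\dots\wedge\omega_{\alpha_k}$ lies in $W_k$. Up to sign, its $k$-fold residue is the alternation of
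\[
{\rm pr}_1^*\alpha_1\wedge\dots\wedge{\rm pr}_k^*\alpha_k .
\]
Every form on $D^k$ is a sum of such products, because $D^k$ is a closed subspace of the $k$-fold fiber product of $\Xt$ over $Y$.
\end{proof}

In higher corank we extend the sheaves $\E_k^j$ across $Y\setminus U$. For the next three lemmas assume that $U\ne Y$, so that $d\ge6$.

We use Ronga's model of the double point space \cite{Ro}. Let $\dd$ be the ideal of the diagonal in $\Xt\times\Xt$, let $\pi:B\to\Xt\times\Xt$ be its blowup, and put $\OO(1)=\dd\OO_B$. The differences $F_i(x)-F_i(x')$ define a section of $\OO(1)^{d+1}$. Let $D\subset B$ be its zero scheme.

Away from the exceptional divisor, $D$ is smooth of dimension $d-1$ by (F1). Its points on the exceptional divisor are the lines in the kernels of $dF$, and by (F1) these form a set of dimension at most $d-2$. So $D$ is a reduced local complete intersection of dimension $d-1=N-2$. Over $U$ its equations become the divided differences that define $D^2$, and $\pi$ identifies $D$ with $D^2$. We regard
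\[
T_b=\pi_*\OO_D(b)
\]
as a finite $R$-module.

\begin{lemma}\label{Tb}
For $-1\le b\le2$, the higher direct images of $\OO_D(b)$ vanish and $T_b$ is Cohen--Macaulay of codimension $2$ over $R$. For $b=0,1,2$ the map $\dd^b\to T_b$ is surjective. Moreover $\Ext^2_R(T_1,R)\cong T_1$.
\end{lemma}

\begin{proof}
The canonical bundle of $B$ is $\OO(1-d)$. The complex $R\pi_*\OO(a)$ is
\begin{itemize}
\item the ideal $\dd^a$, of projective dimension at most $d-1$, if $a\ge1$;
\item the structure sheaf, if $1-d\le a\le0$;
\item the derived dual of $\dd^{1-d-a}$, if $a\le-d$. It is represented by free modules in cohomological degrees $0,\dots,d-1$.
\end{itemize}
The Koszul resolution of $\OO_D(b)$ has a sum of copies of $\OO(b-i)$ in degree $-i$, for $0\le i\le d+1$. The first case occurs only for $i\le1$, and the third only for $i\ge d-1$. Therefore $R\pi_*\OO_D(b)$ is represented by free modules in degrees $-(d+1),\dots,0$.

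This complex has no cohomology in negative degrees. So it is a single module of projective dimension at most $d+1$ on $\Xt\times\Xt$. As its support has codimension $d+1$, it is Cohen--Macaulay.

If $b\ge0$, then $R^i\pi_*\OO(b-i)=0$ for all $i\ge1$, which gives the surjectivity. Finally, the dualizing sheaf of $D$ is $\OO_D(2)$ by adjunction, and the last assertion follows from Grothendieck duality.
\end{proof}

\begin{lemma}\label{double}
The sheaves $\E_2^0$ and $\E_2^1$ extend to coherent sheaves on $Y$ of projective dimension at most $2$ and $3$, respectively.
\end{lemma}

\begin{proof}
The alternating part of $T_0$ extends $\E^0_2$. The alternating part of $\pi_*\Omega^1_D$ extends $\E_2^1$, and we bound its projective dimension. Components of $\Xt\times\Xt$ that miss the diagonal contribute Cohen--Macaulay modules, since $D$ is smooth there.

On the other components write $x=m+ev$ and $x'=m-ev$. Here $v_1,\dots,v_d$ are sections of $\OO(1)$, and the section $e$ of $\OO(-1)$ defines the exceptional divisor. The involution changes the sign of $e$. The Euler sequence and the conormal sequence are equivariant and read
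\begin{gather*}
0\to\Omega^1_B|_D\to\OO_D(-1)^d\,dv\oplus\OO_D(1)\,de\oplus\OO_D^d\,dm\to\OO_D\to0,\\
0\to\OO_D(-1)^{d+1}\to\Omega^1_B|_D\to\Omega^1_D\to0 .
\end{gather*}
The last map of the first sequence is contraction with $\sum v_i\,\partial/\partial v_i-e\,\partial/\partial e$.

An alternating element of $T_0$ lifts to an alternating function on $\Xt\times\Xt$. Such a function lies in $\dd$, so the element lies in $eT_1$. Thus the first sequence stays exact after taking direct images and alternating parts. By Lemma~\ref{Tb}, the alternating part of $\pi_*(\Omega_B^1|_D)$ is the kernel of a surjection between Cohen--Macaulay modules of codimension $2$. So its projective dimension is at most $2$. The second sequence stays exact because $R^1\pi_*\OO_D(-1)=0$, and it gives the bound $3$.
\end{proof}

\begin{lemma}\label{triple}
The sheaf $\E_3^0$ extends to a coherent sheaf on $Y$ of projective dimension at most $3$.
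\end{lemma}

\begin{proof}
We have $T_2=\dd T_1\subset T_1\subset T_0$ by Lemma~\ref{Tb}. The module
\[
Q=\{(\beta_1,\beta_2)\in T_1\oplus T_1\mid\beta_1-\beta_2\in T_2\}
\]
is an extension of $T_1$ by $T_2$, so it is Cohen--Macaulay of codimension $2$. Define
\[
\phi:T_1\otimes_RA\to Q,\qquad \beta\otimes a\mapsto(a(x)\beta,\;a(x')\beta).
\]
The differences $a(x)-a(x')$ generate $\dd$, so $\phi$ is surjective. Let $K$ be its kernel. On $U$, evaluating $a$ at the third point gives a map $\rho:K\to\OO_{D^3}$, where we omit direct images from the notation.

Outside a set of codimension $4$, the divisor $X$ is a union of at most three transversal sheets or a Whitney umbrella. In the first case $T_1\otimes A$ is a sum indexed by triples $(i,j,l)$ of sheets with $i\ne j$. The module $K$ is the part with $l\ne i,j$, and $\rho$ is an isomorphism. In the second case $T_1\otimes A=T_1[s']/(s'^2-s^2)\cong Q$, so $K=0$. In particular, $K$ is supported in codimension at least $3$.

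We claim that $\pd(T_1\otimes A)\le3$. Choose a free resolution $0\to P_1\to P_0\to A\to0$, and let $H$ be the kernel of $T_1\otimes P_0\to Q$. Then $H$ is Cohen--Macaulay of codimension $2$, and the cokernel of $T_1\otimes P_1\to H$ is $K$. Apply the functor $(-)^\dagger=\Ext_R^2(-,R)$ to obtain
\[
T_1^\dagger\otimes P_0^*\longrightarrow H^\dagger\longrightarrow T_1^\dagger\otimes P_1^* .
\]
The first map is surjective because $\Ext^3_R(Q,R)=0$. The second is injective because $K$ has codimension at least $3$. The cokernel of the composition is $T_1^\dagger\otimes\Ext^1_R(A,R)\cong T_1\otimes A$. This module is therefore the cokernel of an injection between modules of projective dimension at most $2$, which proves the claim.

It follows that $\pd K\le3$. Hence all associated primes of $K$ have height $3$, and the local computation above shows that $\rho$ is injective.

For $a,b\in A$ let $[a,b]\in T_1$ be the class of $a(x)b(x')-b(x)a(x')$. For $a,b,c\in A$, the element
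\[
[a,b]\otimes c+[b,c]\otimes a+[c,a]\otimes b
\]
lies in $K$, since a determinant with two equal columns vanishes. Its image under $\rho$ is the alternation of $a(x_1)b(x_2)c(x_3)$, and such functions generate $\E_3^0$. So $\E_3^0\subset K\subset\OO_{D^3}$ on $U$. Projecting to the alternating part gives an idempotent endomorphism of $K|_U$ with image $\E^0_3$. By Lemma~\ref{ext} it extends to $K$, and the image of the extension is the required sheaf.
\end{proof}

\begin{theorem}[\bf Logarithmic forms]\label{tame}
Let $X$ be the image of a stable germ $F:(\C^{N-1},S)\to(\C^N,0)$. If $F$ has corank at most one or if $p\le3$, then
\[
\pd\Omega^p(\log X)\le p .
\]
\end{theorem}

\begin{proof}
In corank at most one we have $U=Y$, and the assertion follows from Lemma~\ref{res} and \eqref{pdE}.

Otherwise $p\le3$. Each quotient $W_k/W_{k-1}$ extends from $U$ to a coherent sheaf on $Y$ of projective dimension at most $p$. For $k=0$ and $k=1$ take $\Omega_Y^p$ and $F_*\Omega^{p-1}_{\Xt}$, and for $k=2,3$ use Lemmas~\ref{double} and~\ref{triple}. Let $j$ be the inclusion of $U$. Since $Y\setminus U$ has codimension at least $7$, Lemma~\ref{ext} applies to these extensions. By induction on $k$, we have $R^1j_*j^*W_k=0$, and the sheaves $j_*j^*W_k$ have the chosen extensions as successive quotients. By reflexivity $j_*j^*W_p=\Omega^p(\log X)$, which finishes the proof.
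\end{proof}

A divisor that satisfies these bounds for all $p$ is called \emph{tame}. The notion comes from hyperplane arrangements; see \cite{Wa} for its use in the study of Jacobian ideals.

\section{Specialization and Mond's conjecture}

We now convert Theorem~\ref{tame} into a statement about $J/I$. The complex below is the Buchsbaum--Rim complex \cite{BR}, with Koszul cycles in place of the exterior powers of a free module. Related complexes appear in the theory of residual intersections \cite{Ha} and of almost free divisors \cite{Mo3}.

\begin{proposition}\label{crit}
Let $G\in R=\C\{y_0,\dots,y_n,u_1,\dots,u_r\}$ be reduced, with $\chi(G)=G$ for some vector field $\chi$. Define $X$, $\Theta$ and $M$ as before. Assume that $M$ is finite over $\C\{u\}$, that $\pd\Theta\le n$, and that $\pd\Omega^p(\log X)\le p$ for $p\le n-1$. Then $M$ is free over $\C\{u\}$.
\end{proposition}

\begin{proof}
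Let $Z^q$ be the module of holomorphic $q$-forms $\omega$ with $dG\wedge\omega=0$. For $\omega\in Z^{p+1}$, contraction with $\chi$ gives $G\omega=dG\wedge\iota_\chi\omega$. So $\omega\mapsto\iota_\chi\omega/G$ maps $Z^{p+1}$ to $\Omega^p(\log X)$, and $dG\wedge-$ is a left inverse. Hence $\pd Z^{p+1}\le p$ for $p\le n-1$. Contraction with the volume form identifies $\Theta_0$ with $Z^{N-1}$, so $\pd Z^{N-1}\le n$.

Let $V$ be the vector space with basis $du_1,\dots,du_r$, and set
\[
L_0=(Z^N)^r\cong R^r,\qquad L_1=Z^{N-1},\qquad L_i=\Sym^{i-2}V\otimes Z^{n+2-i}
\]
for $2\le i\le n+1$. These modules form a complex $L$ with the differentials
\begin{align*}
L_1\to L_0&:\quad\omega\mapsto(du_j\wedge\omega)_j,\\
L_2\to L_1&:\quad\omega\mapsto du_1\wedge\dots\wedge du_r\wedge\omega,\\
L_i\to L_{i-1}&:\quad P\otimes\omega\mapsto\textstyle\sum_j\partial_jP\otimes du_j\wedge\omega\qquad(i\ge3).
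\end{align*}
Here $\partial_j$ is the derivative with respect to the $j$-th basis vector of $V$. By \eqref{pres} we have $H_0(L)=M$. Moreover,
\begin{equation}\label{amp}
\pd L_i\le n+1-i\quad\text{for all } i .
\end{equation}

We show that $L$ is exact at every prime $\p$ outside the support of $M$. After localizing at $\p$, there are $\eta_1,\dots,\eta_r\in\Theta_0$ with $\eta_i(u_j)=\delta_{ij}$. The contractions $\iota_{\eta_i}$ and the multiplications $du_j\wedge-$ preserve $Z^\bullet$ and satisfy the Clifford relations. Therefore
\[
Z^\bullet=\textstyle\bigwedge^\bullet V\otimes Z_0^\bullet,\qquad\text{where } Z_0^\bullet=Z^\bullet\cap\bigcap_i\ker\iota_{\eta_i} .
\]
Notice that $Z_0^q=0$ for $q=0$ and for $q>n+1$. The part of $L$ in degrees at least $2$ is the direct sum, over $0\le a\le n-1$, of the complexes
\[
\big(\Sym^aV\to\Sym^{a-1}V\otimes V\to\dots\to\textstyle\bigwedge^aV\big)\otimes Z_0^{n-a}.
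\]
These are exact for $a>0$, and for $a=0$ we are left with $Z_0^n\subset L_2$. Finally,
\[
L_1=\big(\textstyle\bigwedge^rV\otimes Z_0^n\big)\oplus\big(\bigwedge^{r-1}V\otimes Z_0^{n+1}\big).
\]
The differential maps $Z_0^n$ isomorphically onto the first summand, and it maps the second summand isomorphically onto $L_0$. This proves the exactness.

By \eqref{amp}, the complex $L$ is quasi-isomorphic to a complex of free modules in degrees $0,\dots,n+1$. Its homology is supported on the support of $M$. That support has codimension at least $n+1$, because $M$ is finite over $\C\{u\}$. By the Acyclicity Lemma \cite{PS}, the free complex is a resolution of $M$. So $\pd M\le n+1$, and $M$ has depth at least $r$. A finite $\C\{u\}$-module of depth $r$ is free.
\end{proof}

As in \cite{PTUV}, let $L(I)$ denote the finite set of primes $\p\supset I$ such that the analytic spread of $I_\p$ equals the height of $\p$.

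\begin{theorem}[\bf Specialization]\label{spec}
Adopt Setting~\ref{set}.
\begin{enumerate}
\item[(a)] The module $J/I$ is free over $\C\{u\}$, of rank $\mu_I(f)$.
\item[(b)] Every associated prime $\p$ of $J/I$ belongs to $L(I)$ and does not contain $G$. The elements $u_1,\dots,u_r$ form a system of parameters of $R/\p$.
\item[(c)] An element of $J$ belongs to $I$ if and only if, for general $u$, its restriction to the fiber belongs to the Jacobian ideal of $G_u$ at every critical point outside $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
The germ $F$ has the same corank as $f$, and if $n\le4$ then only forms of degree $p\le3$ occur in Proposition~\ref{crit}. So Lemma~\ref{theta}, Lemma~\ref{known}(b) and Theorem~\ref{tame} supply the hypotheses of that proposition. This proves (a).

By (a), the ring $R/\p$ is a finite extension of $\C\{u\}$. Hence $u$ is a system of parameters of $R/\p$, and $V(\p)$ meets the general fiber. By Lemma~\ref{known}(b) it does so outside $X$, so $G\notin\p$ and $J_\p=R_\p$. Since $\p$ is minimal in the support of $J/I$, the ideal $I_\p$ is primary to the maximal ideal. Thus $\p\in L(I)$.

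Part (c) holds because an element of a free $\C\{u\}$-module vanishes if it vanishes in the general fiber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{spec}(a) gives $\dim_\C\overline M=\mu_I(f)$. By Lemma~\ref{known}(a), the space $T^1_f$ is a quotient of $\overline M$, and it equals $\overline M$ exactly when $g$ belongs to its Jacobian ideal. If $f$ is weighted homogeneous, then $g$ is a unit times a weighted homogeneous polynomial. The Euler field multiplies $g$ by a unit, so equality holds.
\end{proof}

\section{Stability and the multiplicity sequence}

For the ideals of Setting~\ref{set}, integral dependence turns out to be the same as equality. Consequently, the stability of $f$ is detected by the multiplicity sequence $c_0,\dots,c_N$ of Achilles and Manaresi. For corank one germs, the equivalence of (1) and (2) below is due to \cite{GN}.

\begin{corollary}
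In Setting~\ref{set} the following are equivalent:
\begin{enumerate}
\item $f$ is stable;
\item $\mu_I(f)=0$;
\item $J=I$;
\item $J$ is integral over $I$;
\item $c_i(I)=c_i(J)$ for $0\le i\le N$.
\end{enumerate}
\end{corollary}

\begin{proof}
Lemma~\ref{known}(b) shows that (1) implies (3), and (3) clearly implies (4). If (4) holds, then $V(I)=V(J)\subset X$. So no $G_u$ has a critical point outside $X$, which gives (2). Theorem~\ref{main} shows that (2) implies (1). The equivalence of (4) and (5) is \cite[4.2]{PTUV}.
\end{proof}

The proof of Lemma~\ref{known} only uses that stable perturbations exist and that the stable germs of the maps $f_u$ are weighted homogeneous. Both facts hold throughout the nice dimensions \cite{MN}. By Proposition~\ref{crit}, a positive answer to the following question would therefore settle the remaining cases of Conjecture~\ref{conj}.

\begin{problem}
Let $X$ be the image of a stable germ $(\C^{N-1},S)\to(\C^N,0)$ of corank at least two. Is $\pd\Omega^p(\log X)\le p$ for $4\le p\le13$?
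\end{problem}

\end{document}
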